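\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\title{Calabi--Yau pencils of K3 surfaces with two singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine the characteristics $p>0$ in which a Calabi--Yau threefold can be fibred in K3 surfaces with rational double points so that at most two fibres are singular. They are the primes $p\leq 41$ together with $53$ and $61$. The threefolds we construct are projective and do not lift to characteristic zero.
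\end{abstract}

\section{Introduction}
A \emph{Calabi--Yau threefold} over an algebraically closed field $k$ is a smooth projective threefold $X$ with $\omega_X\cong\OO_X$ and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. By a \emph{K3 pencil} on $X$ we mean a morphism $f\colon X\to\PP^1$ all of whose fibres are K3 surfaces with at most rational double points.
Over the complex numbers a non-isotrivial family of K3 surfaces over $\PP^1$ has at least three singular fibres \cite{VZ}. This fails in characteristic $p$. Starting from Moret-Bailly's family of abelian surfaces \cite{MB}, Schr\"oer \cite{Schr} found Calabi--Yau threefolds in characteristics $2$ and $3$ with a K3 pencil without singular fibres. Such smooth pencils were studied further by Ekedahl \cite{Ek}.

Like Hirokado's earlier example \cite{Hi}, these threefolds have $b_3=0$ and therefore do not lift to characteristic zero. Schoen asked for projective examples in characteristic $p>3$ \cite[Question 10.2(i)]{Scho}. Non-liftable Calabi--Yau algebraic spaces of dimension three are known for many primes \cite{Scho,CvS,CS}, and projective examples of dimension $2p$ for all $p\geq5$ \cite{AZ}. A projective threefold in characteristic $5$ was recently obtained by Burek, Chmiel, Cynk and Oczko \cite{BCCO}.

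Here we decide, for every prime, whether a K3 pencil on a Calabi--Yau threefold can have fewer than three singular fibres. In particular we obtain non-liftable projective Calabi--Yau threefolds in twelve characteristics larger than $5$.

\begin{thm}\label{thm:main}
Let $k$ be algebraically closed of characteristic $p>0$. There is a Calabi--Yau threefold $X$ over $k$ with a K3 pencil having at most two singular fibres if and only if
\[p\in\{2,3,5,7,11,13,17,19,23,29,31,37,41,53,61\}.\]
For each of these primes one can choose $X$ with $b_3(X)=0$, so that $X$ does not lift to characteristic zero.
\end{thm}

For large $p$ the fibres of such a pencil are very special.

\begin{thm}\label{thm:structure}
Let $k=\overline{\F}_p$ with $p\geq29$, and let $X$ be a Calabi--Yau threefold with a K3 pencil having at most two singular fibres. Then $b_3(X)=0$, and the geometric generic fibre is a supersingular Kummer surface of Artin invariant $2$.
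\end{thm}

The crystalline Torelli theorem turns both statements into questions about an isometry of finite order of a supersingular K3 lattice. Marked K3 surfaces of Artin invariant at most $2$ form families over $\PP^1$ whose Hodge bundle has degree $p-1$, whereas a Calabi--Yau pencil needs degree $2$. We divide such a family by a Coxeter element of order $(p-1)/2$. It acts trivially on the singular models of the two fibres that it preserves, and the quotient is smooth. Conversely, a degree count shows that for $p\geq29$ the period map of any pencil with two singular fibres factors through one of these lines. This leaves two candidates beyond our list, $43$ and $73$, which are excluded in Section \ref{sec:classification}.

\begin{rem}
The restriction on $p$ concerns pencils as defined above. We make no claim about non-liftable Calabi--Yau threefolds of other kinds in the remaining characteristics.
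\end{rem}

\noindent\textbf{Open problems}
\begin{enumerate}
\itemsep0pt
\item Determine the possible characteristics when the two special fibres may have arbitrary singularities.
\item Decide whether non-liftable Calabi--Yau threefolds exist in infinitely many characteristics.
\end{enumerate}

\section{Lattices}
This section contains the two facts about root lattices on which the classification rests. We refer to \cite{Ni} for discriminant forms and gluing. For a lattice $L$ we write $L^\vee$ for its dual, $L(a)$ for its rescaling by $a$, and $L_\ell=L\otimes\Z_\ell$. Root lattices are positive definite, and $W(R)$ is the Weyl group of $R$. In a hyperbolic lattice, a \emph{root} is a vector of square $-2$.

\begin{lem}\label{lem:orders}
Let $R$ be a root lattice of rank at most $21$, and let $r$ be the order of an eigenvalue of some $g\in W(R)$. Then $r\leq22$, or $r$ is even and $r\leq40$. If $r=21$, then $R$ contains $A_{20}$. If $r=36$, then $R$ has a component $D_n$ with $n\geq19$ on which $g$ has a negative cycle of length $18$.
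\end{lem}
\begin{proof}
We may take $R$ irreducible. For $A_n$, the order $r$ divides the length of a cycle, which is at most $n+1$. For $D_n$, the element $g$ is a signed permutation with an even number of negative cycles. Its characteristic polynomial is a product of factors $x^j-1$ with $j\leq n$ and $x^j+1$ with $j\leq n-1$. For $E_6,E_7,E_8$, the order $r$ divides a degree of the Weyl group \cite{Sp}, that is, one of $2,5,6,8,9,10,12,14,18,20,24,30$.
\end{proof}

The next lemma uses Kneser's neighbour construction.

\begin{lem}\label{lem:neighbour}
Let $p\geq5$ be one of the primes in Theorem \ref{thm:main} and $m=(p-1)/2$. Put $R=A_{m-1}$ if $m$ is odd and $R=D_{m/2+1}$ if $m$ is even, where $D_2=A_1\oplus A_1$. There are a Coxeter element $g\in W(R)$, of order $m$, and a $g$-stable lattice $R'\subset R\otimes\Q$ such that
\begin{enumerate}
\item[(1)] $R^0=R\cap R'$ has index $p$ in $R$ and in $R'$, and has no vector of square $2$;
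\item[(2)] $g$ acts on $R/R^0$ and on $R'/R^0$ by scalars of order $m$;
\item[(3)] $R'$ is isometric to $R$.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $R$ in the standard way in a lattice $I$. For odd $m$ we have $I=\Z^m$, and we let $g$ be the cyclic shift. For $m=2n$ we have $I=\Z^{n+1}$, and we let $g$ be a negative cycle on the first $n$ coordinates and $-1$ on the last one.

Let $\eta$ generate the group of squares in $\F_p^\times$. If $p>5$, then the non-zero coordinates of an $\eta$-eigenvector in $I/pI$ run through a coset of the squares (modulo $\pm1$ if $m$ is even). So after a suitable choice of signs and order, the numbers in the following table are the coordinates of a vector $y\in I$ with $gy\equiv\eta y \bmod p$. For $p=31$ the signs are as printed.
\[
\begin{array}{c|c|l}\hline
p&R&\text{coordinates of }y\\ \hline
5&D_2&3,4\\
7&A_2&2,3,6\\
11&A_4&1,2,4,6,8\\
13&D_4&3,4,12,0\\
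17&D_5&3,6,10,12,0\\
19&A_8&1,2,3,4,5,6,7,10,11\\
23&A_{10}&1,2,3,4,5,6,7,8,9,10,12\\
29&D_8&2,3,8,10,12,14,18,0\\
31&A_{14}&1,2,4,5,7,8,9,10,14,16,18,19,20,-6,-3\\
37&D_{10}&2,5,6,8,13,14,15,17,19,0\\
41&D_{11}&1,2,4,5,8,9,10,18,21,25,0\\
53&D_{14}&1,4,6,7,9,10,11,13,15,16,17,25,29,0\\
61&D_{16}&1,3,4,5,9,12,13,14,15,16,19,20,22,25,27,0\\ \hline
\end{array}
\]
For $p\neq31$ we have $y^2=p^2$. For $p=31$ we have $y^2=2p^2$, and the coordinates add up to $4p$. In all cases no root of $R$ is orthogonal to $y$ modulo $p$.

Set $I^0=\{x\in I_p\mid (x,y)\equiv0 \bmod p\}$ and $I'=I^0+\Z_p\,y/p$. The lattice $I'$ is integral. Suppose that $y'=ay+pz$ with $a\in\Z_p^\times$ and $z\in I_p$ has square divisible by $p^2$. Then $z\in I^0$, and hence $y'/p\in I'$. Taking $y'=gy$ shows that $I'$ is $g$-stable. For odd $m$, the vector $(1,\dots,1)$ lies in $I^0$ and its square is a unit, so it splits off $I_p$, $I^0$ and $I'$.

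Define $R'$ by $R'_p=I'\cap(R\otimes\Q_p)$ and $R'_\ell=R_\ell$ for $\ell\neq p$. Then $R^0=\{x\in R\mid(x,y)\equiv0\bmod p\}$, and $g$ acts on the two quotients by $\eta^{-1}$ and $\eta$. This gives (1) and (2).

Since $\det R'=\det R$, for (3) it suffices to find a copy of $R$ in $R'$. The vectors $\varepsilon_i=g^iy/p$ have inner products in $\Z[1/p]\cap\Z_p=\Z$.

Let $m$ be odd. Then $\varepsilon_0,\dots,\varepsilon_{m-1}$ are distinct up to sign. For $p\neq31$ they have square $1$, so they are orthonormal. For $p=31$ they have square $2$, so $(\varepsilon_0,\varepsilon_i)\leq1$ for $0<i<15$. As $\sum_{i=0}^{14}(\varepsilon_0,\varepsilon_i)=4^2$, equality holds throughout. In both cases the differences $\varepsilon_i-\varepsilon_j$ lie in $R'$ and span $A_{m-1}$.

Let $m=2n>2$. Then $\varepsilon_0,\dots,\varepsilon_{n-1}$ and the last unit vector of $I$ are orthonormal. Their integral combinations of even square lie in $R'$ and form $D_{n+1}$. For $p=5$ the same argument applies to $(3,4)/5$ and $(4,-3)/5$.
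\end{proof}

\section{Supersingular K3 surfaces and the Torelli theorem}
We collect what we need from the work of Artin \cite{Ar1}, Rudakov--Shafarevich \cite{RS} and Ogus \cite{Og1,Og2}; see also \cite{BL}. Let $p\geq5$.

A K3 surface is \emph{supersingular} if its Picard number is $22$. By the Tate conjecture \cite{MP} this is equivalent to its height being infinite. Its Picard lattice $N$ is even of signature $(1,21)$, and $N^\vee/N\cong(\Z/p)^{2\sigma}$, where $1\leq\sigma\leq10$ is the \emph{Artin invariant}. These properties determine $N$ up to isometry, and every $\sigma$ occurs. The surfaces with $\sigma\leq2$ are Kummer surfaces. The quadratic $\F_p$-space
\[V=N^\vee/N\cong pN^\vee/pN\subset N/pN\]
is non-degenerate and non-split.

\begin{lem}\label{lem:square}
The lattice $N$ has no sublattice of rank $20$ whose determinant is a non-zero square modulo $p$.
\end{lem}
\begin{proof}
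Such a sublattice $A$ splits off over $\Z_p$. Thus $\sigma=1$ and $N_p=A_p\oplus B(p)$ with $B$ unimodular of rank $2$. From $\det N=-p^2$ we see that $-\det B$ is a square. Then $V$ is split, which is a contradiction.
\end{proof}

Let $\varphi=\mathrm{id}\otimes\mathrm{Frob}$ act on $V_k=V\otimes k$. A maximal isotropic subspace $K\subset V_k$ is \emph{characteristic} if $K\cap\varphi K$ is a hyperplane in $K$. These subspaces form a smooth projective scheme $M_N$ of dimension $\sigma-1$. We set
\[N_K=\{x\in N^\vee\mid x\bmod N\in K\}.\]
A \emph{marking} of a K3 surface $Z$ is an isometric embedding $N\to\Pic Z$. The \emph{period} of a marked surface is the characteristic subspace $K$ such that $\varphi K$ is the kernel of $c_1\colon N\otimes k\to H^2_{\mathrm{dR}}(Z)$. One has $\Pic Z=N_K$ and $c_1(K)=H^0(Z,\omega_Z)$. In families we allow the total space to be an algebraic space.

\begin{thm}[{\cite[Thms.\ 2.7 and III$'$]{Og2}}]\label{thm:ogus}
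Marked K3 surfaces have a fine moduli space, and the period map from this space to $M_N$ is \'etale. The points over $K$ correspond bijectively, via their ample cones, to the chambers cut out in $\{x\in N\otimes\R\mid x^2>0\}$ by the roots of $N_K$.
\end{thm}

Consider a marked family over a smooth projective curve, with Hodge bundle $\lambda$. Its periods form a subbundle $K\subset V\otimes\OO$. The Frobenius pull-back $F^*K$ has fibres $\varphi K_t$, and $K'=K\cap F^*K$ is a subbundle of corank one in both. The map $c_1$ and the bilinear form give
\[K/K'\cong\lambda,\qquad F^*K/K'\cong\lambda^{-1}.\]
Taking degrees, we obtain
\begin{equation}\label{eq:degree}
2\deg\lambda=-(p-1)\deg K.
\end{equation}

For $\sigma=2$ every isotropic plane is characteristic, because $\varphi$ exchanges the two rulings of the quadric in $\PP(V_k)$. So $M_N$ is the disjoint union of two projective lines. On each of them $\deg K=-2$, and each isotropic line of $V_k$ lies in exactly one plane of each ruling.

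\section{Rational double points}
We now turn to the singular fibres. The following description of simultaneous resolutions goes back to Brieskorn; see \cite{Ar2,SB} for positive characteristic.

\begin{thm}\label{thm:brieskorn}
Consider a rational double point of type $R$, of rank $r$ and Coxeter number $h$, with $p\nmid\#W(R)$. Its semiuniversal deformation has an equation
\[\Phi(x,y,z)+a_1\mu_1+\dots+a_{r-1}\mu_{r-1}+a_r=0,\]
where the $\mu_j$ are non-constant monomials in $x,y,z$. Its simultaneous resolutions are represented by the formal neighbourhood of $0$ in $R\otimes k$. The map from this space to the base of the deformation is the quotient by $W(R)$. It is given by homogeneous invariants $a_j$, of degree less than $h$ for $j<r$ and of degree $h$ for $j=r$. The monodromy acts on the second cohomology of the resolution through the reflection action of $W(R)$.
\end{thm}

In what follows $\ell\neq p$ is a prime, and the \emph{monodromy} of a pencil is that of $R^2f_*\Q_\ell$ over the locus where $f$ is smooth.

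\begin{lem}\label{lem:b3}
Let $f\colon X\to\PP^1$ be a K3 pencil on a Calabi--Yau threefold. Suppose that $f$ is smooth over $\Gm$, with finite monodromy of order prime to $p$. Then $b_3(X)=0$, and $X$ does not lift to characteristic zero.
\end{lem}
\begin{proof}
The fibres have no odd $\ell$-adic cohomology, so $H^3(X,\Q_\ell)=H^1(\PP^1,R^2f_*\Q_\ell)$. The second cohomology of a fibre injects into that of its resolution. Together with the local invariant cycle theorem \cite[3.6.1]{De} this gives $R^2f_*\Q_\ell=j_*j^*R^2f_*\Q_\ell$, where $j\colon\Gm\to\PP^1$ is the inclusion. Over $\overline{\Q}_\ell$, the sheaf $j^*R^2f_*\Q_\ell$ is a sum of Kummer sheaves $\mathcal{L}$, and $H^1(\PP^1,j_*\mathcal{L})=0$ for each of them. Thus $b_3(X)=0$.

The rest is Hirokado's argument \cite{Hi}. A formal lifting is projective because $H^2(X,\OO_X)=0$, and it has trivial canonical bundle because $H^1(X,\OO_X)=0$. Its generic fibre then has $b_3\geq2$ by Hodge theory, contrary to smooth proper base change.
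\end{proof}

\section{Coxeter quotients}
In this section we construct the threefolds.

\begin{prop}\label{prop:existence}
Let $p$ and $R$ be as in Lemma \ref{lem:neighbour}. There is a Calabi--Yau threefold $X$ in characteristic $p$ with $b_3(X)=0$ and with a K3 pencil having exactly two singular fibres, both of singularity type $R$.
\end{prop}
\begin{proof}
We keep the notation $m,g,R',R^0$ of Lemma \ref{lem:neighbour}. Every component of $R$ has Coxeter number $m$, and $p\nmid\#W(R)$.

\emph{Step 1: the lattice.}
Let $q_1$ be the discriminant form of the supersingular K3 lattice with $\sigma=1$. The form $q_R\oplus q_1$ has length at most $2$ and signature $\rank R-20$ modulo $8$. Since $\rank R\leq16$, there is an even lattice $S$ of signature $(1,21-\rank R)$ with this discriminant form \cite[Cor.\ 1.10.2]{Ni}. Glue $S$ to $R(-1)$ along $R^\vee/R$. The result is an even lattice $P$ of signature $(1,21)$ with discriminant form $q_1$, and $P_p=S_p\oplus R(-1)_p$. As $g$ is a product of reflections in roots, it extends to $P$ by the identity on $S$.

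Replace the summand $R(-1)_p$ by $R^0(-1)_p$, respectively $R'(-1)_p$, and change nothing at the other primes. This defines $g$-stable lattices $N$ and $P'$ with $N=P\cap P'$. The lattice $N$ is the supersingular K3 lattice with $\sigma=2$. Its discriminant space is $V=V_1\oplus V_2$. Here $V_1$ is a hyperbolic plane with isotropic lines $P/N$ and $P'/N$, and $g$ is trivial on the plane $V_2$ coming from $S$.

Let $T\cong\PP^1$ be a component of $M_N$. It is preserved by $g$, since $\det g|_V=1$. Choose the coordinate $t$ so that $K_0\supset P/N$ and $K_\infty\supset P'/N$. Then $N_{K_0}=P$ and $N_{K_\infty}=P'$, and $g$ fixes $0$ and $\infty$. The plane $K_0$ is spanned by $P/N$ and a line in $V_2\otimes k$. So $g$ acts on the tangent line $\bigwedge^2K_0^\vee$ by a scalar of order $m$. Thus $G=\langle g\rangle$ acts faithfully on $T$, with quotient map $s=t^m$.

\emph{Step 2: the family.}
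There are only finitely many lattices $N_{K_t}$. Choose $H\in S$ with $H^2>0$ so general that any of their roots which is orthogonal to $H$ is orthogonal to $S$. The class in $V$ of such a root is an isotropic vector of $V_1$. It is non-zero, because $R^0$ has no roots. Hence $N_{K_t}$ has no root orthogonal to $H$ for $t\neq0,\infty$. For $t=0$ and $t=\infty$ we get exactly the roots of $R$ and of $R'$.

Choose $H'\in N$ orthogonal to no root of any $N_{K_t}$, and such that $H$ lies in the closure of the chamber of $H'$ for every $t$. By Theorem \ref{thm:ogus}, the open part of the moduli space over $T$ on which $H'$ is ample is \'etale and bijective over $T$. So it is isomorphic to $T$, and we obtain a smooth projective marked family $\cZ\to T$. Its Hodge bundle has degree $p-1$ by \eqref{eq:degree}.

The class $H$ is nef and big on all fibres. It is represented by a line bundle, as $\operatorname{Br}(T)=0$. Nef and big line bundles on K3 surfaces are semiample and have no higher cohomology. Hence the relative section ring of $H$ defines a contraction $\cZ\to\cY$ over $T$, compatible with base change. The fibres $Y_0$ and $Y_\infty$ of the projective family $\cY\to T$ have singularities of type $R\cong R'$, and all other fibres are smooth.

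Over $\Gm$ the class $H$ is ample and $g$-invariant, so $G$ acts on $\cZ|_{\Gm}$ by Theorem \ref{thm:ogus}. The special fibres are not ruled. Therefore the birational action of $G$ on $\cZ$ is by isomorphisms in codimension one \cite{MM}. It preserves $H$ up to pull-backs from $T$, and so it induces a regular action on $\cY$. We put $X=\cY/G$.

\emph{Step 3: $G$ acts trivially on $Y_0$ and $Y_\infty$.}
The action of $g$ on $Y_0$ lifts to an automorphism $\gamma$ of the minimal resolution $Z_0$, and $\Pic Z_0=P$. Every class in $S$ whose ray is close to that of $H$ defines the same contraction, so it has a multiple which descends to $\cY$. These classes are $g$-invariant and span $S\otimes\Q$. Thus $\gamma^*$ is trivial on $S$, and by the gluing it is trivial on $R^\vee/R$. On the other hand $\gamma$ permutes the exceptional curves, so it acts on $R$ by a symmetry of the Dynkin diagram. In types $A$ and $D$, including $D_2$, such symmetries act faithfully on $R^\vee/R$. Hence $\gamma^*$ is trivial on $P$, and $\gamma=\mathrm{id}$ because marked surfaces have no automorphisms. The argument for $Y_\infty$ is the same, with $P'$ and $R'$.

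It follows that every $G$-eigenfunction near $Y_0$ with non-trivial character is divisible by $t$. So $\OO_{\cY}=\bigoplus_{i=0}^{m-1}t^i\OO_X$ there, and likewise at $\infty$. In other words
\[\cY=X\times_{\PP^1}T.\]
The induced map $f\colon X\to\PP^1=T/G$ is therefore flat and projective, with the same fibres as $\cY\to T$. Its Hodge bundle has degree $(p-1)/m=2$. Hence $\omega_X\cong\OO_X$. The Leray spectral sequence gives $H^1(X,\OO_X)=H^2(X,\OO_X)=0$.

\emph{Step 4: $X$ is smooth.}
By symmetry it suffices to consider a singular point $x$ of $Y_0$. The class $\delta$ of an exceptional curve over $x$ is not in $N$, so $P=N+\Z\delta$. If this curve extended to $\cZ$ modulo $t^2$, then that first order deformation would be $P$-marked. It would then be trivial, since the moduli space of $P$-marked surfaces is smooth of dimension $0$. This is impossible, as $T$ is open in the moduli space of $N$-marked surfaces.

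By Theorem \ref{thm:brieskorn}, the deformation of $(Y_0,x)$ given by $X$ is described by series $a_j\in sk[[s]]$. The resolution $\cZ$ corresponds to an arc $\alpha(t)=\alpha_1t+\cdots$ in $R\otimes k$ lying over them, and we have just seen that $\alpha_1\neq0$. If the invariant $a_j$ has degree $d_j$, then $a_j(\alpha_1)$ is the coefficient of $t^{d_j}$ in $a_j(\alpha(t))\in k[[t^m]]$. For $j<r$ we have $d_j<m$, so $a_j(\alpha_1)=0$; this is the familiar behaviour of invariants on an eigenvector of a Coxeter element \cite{Sp}. The invariants have no common zero other than the origin. Therefore $a_r(\alpha_1)\neq0$, and $a_r$ has order exactly one in $s$. The local equation of $X$ thus has non-zero $s$-derivative at $x$.

Finally, the monodromy is $G$, so $b_3(X)=0$ by Lemma \ref{lem:b3}.
\end{proof}

\section{The period map of a pencil}
The aim of this section is Theorem \ref{thm:structure}, in a more precise form. Let $k=\overline{\F}_p$ with $p\geq29$, and put $m=(p-1)/2$. Let $f\colon X\to\PP^1$ be a K3 pencil on a Calabi--Yau threefold which is smooth over $\Gm$. Its Hodge bundle is $\OO(2)$.

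\begin{lem}\label{lem:supersingular}
The monodromy of $f$ is cyclic of finite order $e$ prime to $p$, and the geometric generic fibre is supersingular.
\end{lem}
\begin{proof}
Choose $\ell$ to be a primitive root modulo $p$. Since $p-1>22$, the pro-order of $\mathrm{GL}_{22}(\Z_\ell)$ is prime to $p$. So the monodromy is tame, and it is generated by the local monodromy at $0$. The latter is finite by Theorem \ref{thm:brieskorn}.

Take a finite cover $C\to\PP^1$ over which the monodromy is trivial and the family has a simultaneous resolution. This is a smooth proper family of K3 surfaces whose Hodge bundle $\lambda$ is the pull-back of $\OO(2)$. Descend it to a finite field. Its second $\ell$-adic cohomology is geometrically constant, so all closed fibres have the same Newton polygon and hence the same height. If this height were a finite number $n$, the $n$-th Hasse invariant would be a nowhere vanishing section of $\lambda^{p^n-1}$ \cite{vdGK}. But $\deg\lambda>0$. So the height is infinite on all of $C$.
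\end{proof}

Let $N$ be the Picard lattice of the geometric generic fibre, $\sigma$ its Artin invariant, and $g\in O(N)$ a generator of the monodromy. Let $T=\PP^1$ be the cover given by $s=t^e$. The pulled back family is $N$-marked over $\Gm$. Its period map extends to $T$ and defines a subbundle $K\subset V\otimes\OO_T$. There is a primitive $e$-th root of unity $\xi$ with $gK_t=K_{\xi t}$. Applying \eqref{eq:degree} over the curve $C$ above, we find
\begin{equation}\label{eq:d}
d:=-\deg K=\frac{4e}{p-1}=\frac{2e}{m}.
\end{equation}

For $c\in\{0,\infty\}$, the minimal resolution $Z_c$ of the fibre over $c$ has period $K_c$ and Picard lattice $P_c=N_{K_c}$. Let $R_c(-1)\subset P_c$ be spanned by the exceptional curves. By Theorem \ref{thm:brieskorn} we have $g\in W(R_c)$. This has two consequences.
\begin{enumerate}
\item[(a)] The eigenvalues of $g$ on $V_k$ have order at most $40$, by Lemma \ref{lem:orders}.
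\item[(b)] The isometry $g$ is trivial on $K_c/K'_c$ and on its dual $\varphi K_c/K'_c$. Indeed, reflections in divisor classes fix the line $H^0(Z_c,\omega)\subset H^2_{\mathrm{dR}}(Z_c)$ pointwise.
\end{enumerate}

\begin{lem}\label{lem:linear}
For $c\in\{0,\infty\}$ and every $t\in T$, the intersection $K_t\cap\varphi K_c$ is a hyperplane in $K_t$.
\end{lem}
\begin{proof}
We may take $c=0$. The bundle $K$ is not constant, since $d>0$. Let $\nu\geq1$ be maximal such that $K$ is constant modulo $t^\nu$. Then $F^*K$ is constant modulo $t^{p\nu}$.

Work modulo $t^{\nu+1}$. There $K'$ is a hyperplane in the constant module defined by $\varphi K_0$, and it is constant modulo $t^\nu$. Moreover $K'$ determines $K$, because $K/K'$ is one of the two isotropic lines in $K'^\perp/K'$. So $K'$ is the graph of $t^\nu\theta$ for some non-zero map
\[\theta\colon K'_0\to\varphi K_0/K'_0.\]
Equivariance gives $g\theta g^{-1}=\xi^\nu\theta$. By (b), $\xi^{-\nu}$ is an eigenvalue of $g$ on $K'_0$. By (a), $\nu\geq e/40$. Since $p(p-1)>160$, we conclude from \eqref{eq:d} that $p\nu>d$.

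Now consider the map $u\colon K\to(V_k/\varphi K_0)\otimes\OO_T$. It kills $K'$ modulo $t^{p\nu}$, so its $2\times2$ minors vanish at $0$ to order at least $p\nu$. Write $K=\bigoplus\OO(-d_i)$ with $d_i\geq0$. The minors are sections of line bundles of degree $d_i+d_j\leq d$, so they vanish identically. Thus $\rank u_t\leq1$ for all $t$. The parity of the dimension of the intersection of two maximal isotropic subspaces is constant in connected families. As $\rank u_0=1$, the rank is $1$ everywhere.
\end{proof}

\begin{prop}\label{prop:structure}
We have $\sigma=2$. The eigenvalues of $g$ on $V$ are $\eta,\eta^{-1},1,1$ for some $\eta\in\F_p^\times$ of order $m$. The eigenlines for $\eta$ and $\eta^{-1}$ are $P_0/N$ and $P_\infty/N$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:linear}, the spaces $J_t=K_t\cap\varphi K_0$ form a subbundle $J$. The line bundle $Q=(\varphi K_0\otimes\OO_T)/J$ is dual to $K/J$. Hence $\deg K=-2\deg Q$, that is, $\deg Q=e/m$. The quotient map to $Q$ is given by a polynomial
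\[\psi(t)=\sum_{a=0}^{e/m}\psi_at^a,\qquad\psi_a\in(\varphi K_0)^\vee,\]
with $\ker\psi_0=J_0$ and $\ker\psi_{e/m}=J_\infty$. By (b), $\psi_0$ is $g$-invariant. Equivariance then shows that $\psi_{e/m}$ is an eigenvector with eigenvalue $\xi^{e/m}$, which has order $m$. In particular $J_0\neq J_\infty$, and so $K_0\neq K_\infty$.

By parity, $U=K_0\cap K_\infty$ has dimension at most $\sigma-2$. For any $t$, the hyperplanes $K_t\cap\varphi K_0$ and $K_t\cap\varphi K_\infty$ of $K_t$ meet in dimension at least $\sigma-2$, and their intersection lies in $\varphi U$. Therefore $\dim U=\sigma-2$ and $\varphi U\subset K_t$ for all $t$. Taking $t=0,\infty$ gives $\varphi U=U$. So $U$ is defined over $\F_p$ and is contained in the period of the geometric generic fibre. But $N$ is the full Picard lattice of that fibre. Hence $U=0$ and $\sigma=2$.

Let $\eta$ be the eigenvalue of $g$ on the line $K'_0$. By (b) the eigenvalues on $\varphi K_0$ are $\eta$ and $1$. So $\eta$ has order $m$, and it lies in $\F_p$. By duality the eigenvalues on $V$ are $\eta,\eta^{-1},1,1$. The line $K'_0$ is the whole $\eta$-eigenspace, so it is defined over $\F_p$ and its rational points form $P_0/N$. In the same way $P_\infty/N$ is an eigenline for an eigenvalue of order $m$. It differs from $P_0/N$ because $U=0$.
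\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Combine Lemmas \ref{lem:b3} and \ref{lem:supersingular} with Proposition \ref{prop:structure}.
\end{proof}

\section{The classification}\label{sec:classification}
We keep the setting of the previous section. By Proposition \ref{prop:structure}, the element $g\in W(R_0)$ has an eigenvalue of order $m=(p-1)/2$. Since $p\geq29$ is prime, Lemma \ref{lem:orders} leaves
\begin{equation}\label{eq:list}
p\in\{29,31,37,41,43,53,61,73\}.
\end{equation}

\begin{lem}\label{lem:43}
The case $p=43$ does not occur.
\end{lem}
\begin{proof}
Here $m=21$, so $P_0$ contains $A_{20}(-1)$ by Lemma \ref{lem:orders}. Its determinant is $21\equiv8^2\bmod43$. This contradicts Lemma \ref{lem:square}.
\end{proof}

The obstruction for $73$ involves both singular fibres at once.

\begin{lem}\label{lem:73}
The case $p=73$ does not occur.
\end{lem}
\begin{proof}
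Here $m=36$. Let $c\in\{0,\infty\}$. By Lemma \ref{lem:orders}, $R_c$ has a component $D_n$ with $n\geq19$ on which $g$ has a negative cycle of length $18$. Since $\det D_{20}=4$, Lemma \ref{lem:square} gives $n=19$. The remaining components have total rank at most $2$, so all eigenvalues of $g$ outside this cycle have order at most $3$. Hence
\[E=\ker(g^{18}+1)\subset N(-1)\otimes\Q\]
has dimension $18$ and is spanned by the coordinates of the cycle. The lattice $D_{18}$ has no proper even overlattice, so $P_c(-1)\cap E\cong D_{18}$. It has a unique unimodular overlattice $I_c\cong\Z^{18}$, on which $g$ acts as a negative cycle.

The lattices $P_0$ and $P_\infty$ agree away from $p$, hence so do $I_0$ and $I_\infty$. At $p$ they differ. Indeed, $g$ has order prime to $p$, and it acts on $P_\infty/N$ by $\eta^{-1}$, which is a root of $x^{18}+1$. So a generator of $P_\infty/N$ can be represented in $I_\infty\otimes\Z_p$.

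Choose a unit vector $\varepsilon\in I_\infty\setminus I_0$ and put $y=p\varepsilon$. Since $pP_\infty\subset N\subset P_0$, we have $y\in I_0\setminus pI_0$. Since $g$ acts on $P_\infty/N$ by $\eta^{-1}$, we have $gy\equiv\eta^{-1}y\bmod pI_0$. Thus the $18$ coordinates of $y$ represent, modulo sign, either all non-zero squares or all non-squares modulo $73$. The squares between $1$ and $36$ are
\[1,2,3,4,6,8,9,12,16,18,19,23,24,25,27,32,35,36.\]
The sum of the squares of these numbers is $7300$. For the other numbers between $1$ and $36$ it is $16206-7300=8906$. So $y^2\geq7300$, whereas $y^2=73^2=5329$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p=2,3$, the threefolds of \cite{Schr} have $b_3=0$ and carry a smooth K3 pencil. For the other primes in the list, existence is Proposition \ref{prop:existence}. Non-liftability follows from $b_3=0$ as in Lemma \ref{lem:b3}.

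Conversely, suppose that a pencil with at most two singular fibres exists in characteristic $p$. All primes below $29$ are in the list, so assume $p\geq29$. After spreading out and specializing we may take $k=\overline{\F}_p$, and we may place the singular fibres over $0$ and $\infty$. The claim now follows from \eqref{eq:list} and Lemmas \ref{lem:43} and \ref{lem:73}.
\end{proof}

\end{document}
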